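\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\title{The complete Goldstein--Stewartson expansion\\ for the stationary Prandtl equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe to all orders the solutions of the stationary Prandtl equation near a separation point. For any smooth adverse pressure gradient and any monotone datum in Oleinik's class, a solution that separates has a complete asymptotic expansion in quarter powers and logarithms of the distance to separation, as predicted by Goldstein and Stewartson. The expansion contains a sequence of free constants. We show that they determine the profile at separation, and that any finite number of them can be prescribed. In the square root regime we compute the first four corrections to the wall shear. The fourth is logarithmic and does not vanish, so the profile at separation is never $C^8$ in this regime. The proof combines the maximum principle, approximate solutions of arbitrary order, and a pointwise Schauder theory at the separation point.
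\end{abstract}

\tableofcontents

\section{Introduction}

When a slightly viscous fluid moves along a wall against an increasing pressure, the slow fluid next to the wall may come to rest and leave the boundary. In Prandtl's model, the velocity in the boundary layer satisfies
\begin{equation}\label{P}\tag{P}
\begin{gathered}
uu_x+vu_y-u_{yy}=-P(x),\qquad u_x+v_y=0,\qquad x>0,\ y>0,\\
u_{|x=0}=u_0,\qquad u_{|y=0}=v_{|y=0}=0,\qquad \lim_{y\to\infty}u(x,y)=u_E(x).
\end{gathered}
\end{equation}
Throughout, the outer velocity $u_E$ is smooth and positive on an interval $[0,X)$, and the pressure gradient $P=-u_Eu_E'$ is adverse, that is, $P>0$. Separation is signalled by the vanishing of the wall shear
\[
\lambda(x):=\p_yu(x,0).
\]
Our purpose is to determine the full local structure of $u$ at the point where this happens.

\subsection{Setting and earlier results}

We consider data such that, for some $\alpha>0$,
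\begin{equation}\label{H}\tag{H}
\begin{gathered}
u_0\in C_b^{3,\alpha}(\R_+),\quad u_0(0)=0,\quad u_0'(0)>0,\quad u_0'\ge0,\\
u_0(\infty)=u_E(0),\quad u_0''(y)-P(0)=O(y^2).
\end{gathered}
\end{equation}
The local theory is due to Oleinik \cite[Theorem 2.1.1]{OS}. For the monotonicity below see \cite[Lemma 3.1]{DM}, and for the last assertion see \cite[Sections 3 and 6]{SWZ}.

\begin{proposition}\label{prop:Ol}
Under \eqref{H}, equation \eqref{P} has a solution on a maximal interval $[0,x^*)$, $0<x^*\le X$, with the following properties on $[0,\bar x]\times\R_+$ for each $\bar x<x^*$. The functions $u,u_y,u_{yy}$ are bounded and continuous, and $u_x,v$ are locally bounded. Moreover $u_y\ge0$, and $u_y$ has a positive lower bound near $y=0$. If $x^*<X$, then $\lambda(x)\to0$ as $x\to x^*$.
\end{proposition}

When $x^*<X$ we say that the solution \emph{separates} at $x^*$. Goldstein \cite{Go} looked for such solutions as formal series in $(x^*-x)^{1/4}$, with $\lambda\sim C\sqrt{x^*-x}$. His scheme requires certain integrals to vanish, the first of which was studied numerically by Jones \cite{Jo} and Terrill \cite{Te}. Stewartson \cite{St} removed these conditions by adding logarithms, starting at order $(x^*-x)^{3/2}\log(x^*-x)$ in $\lambda$. Infinitely many constants then remain undetermined. The rigorous study of the solution near $x^*$ is Open Problem 5 in \cite[p.~501]{OS}.

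Matsui and Shirota \cite{MS} proved the existence of separation points, and a compactness result for rescaled solutions, due to Caffarelli and E, was announced in \cite{E}. The first proof of Goldstein's law is that of Dalibard and Masmoudi \cite{DM}. They obtain $\lambda\sim C\sqrt{x^*-x}$ when $P\equiv1$, $u_0''\le1$, $u_0'(0)$ is small, and $u_0\in C^7$ is close to an explicit polynomial near the wall. For general data satisfying \eqref{H}, Shen, Wang and Zhang \cite{SWZ} showed that $\lambda\le C(x^*-x)^{1/4}$. Recently Duong, Ghoul, Iyer and Maekawa \cite{DGIM} constructed, for $P\equiv1$ and each integer $k\ge1$, a solution with
\[
\lambda=C(x^*-x)^{k/2}\big(1+O((x^*-x)^{\eps})\big)
\]
for some small $\eps>0$. They also proved that their solution with $k=1$ is stable. Both \cite{DM} and \cite{DGIM} identify the first term of $\lambda$, for specially prepared data.

\subsection{Main results}

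Replacing $u$ by $\mu^2u(x,\mu y)$ multiplies $P$ by $\mu^4$, so we always normalize $P(x^*)=1$. Set
\[
\tau=x^*-x,\qquad \xi=\tau^{1/4},\qquad \mathcal E=4\tau\p_\tau+z\p_z .
\]
The terms of degree $n$ in our expansions belong to the spaces
\[
\cT_n=\xi^n\,\R[\log\tau],\qquad
\cH_n=\big\{f(\tau,z)\in C^\infty([0,\infty)^2\setminus\{0\}):\ (\mathcal E-n)^mf=0\text{ for some }m\big\}.
\]
A \emph{formal solution} is a pair of series
\[
\Psi=\sum_{n\ge3}\Psi_n,\qquad \Delta=\sum_{n\ge2}\Delta_n,\qquad \Psi_3=\frac{z^3}6,\quad \Psi_n\in\cH_n,\quad \Delta_n\in\cT_n,
\]
which satisfies, degree by degree,
\begin{equation}\label{formal}
\Psi_{zzz}-P=\Psi_\tau\Psi_{zz}-\Psi_z\Psi_{\tau z},\qquad \Psi(\tau,\Delta)=\Psi_z(\tau,\Delta)=0 .
\end{equation}
Here $P$ stands for its Taylor series at $x^*$, and the substitution $z=\Delta$ is made in the Taylor series at $z=0$. Thus $\Psi$ is a stream function written in the shifted variable $z=y+\Delta(\tau)$. Its wall shear is $\Psi_{zz}(\tau,\Delta)=:\sum\lambda_n$, with $\lambda_n\in\cT_n$. We denote by $\Psi^N,\Delta^N$ the partial sums over $n\le N$.

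Call a real sequence $c=(c_j)_{j\ge1}$ \emph{admissible} if it is zero or if its first nonzero term, always denoted by $c_k$, is positive. Proposition \ref{prop:formal} attaches a formal solution to each admissible $c$, by an explicit recursion. Its wall shear is $0$ if $c=0$. Otherwise it has the form
\begin{equation}\label{shear}
C\tau^{k/2}+\sum_{n>2k}\tau^{n/4}p_n(\log\tau),\qquad C=\sqrt{c_k},
\end{equation}
with polynomials $p_n$. Choosing $c_{k+1},c_{k+2},\dots$ amounts to choosing the coefficients of $\tau^{k/2+1},\tau^{k/2+2},\dots$ in \eqref{shear}.

\begin{theorem}\label{thm:main}
Let $u_0$ satisfy \eqref{H}, and assume that the solution separates at $x^*$. There is a unique admissible sequence $c$ whose formal solution satisfies, for every $N\ge3$,
\begin{align}
\lambda(x)&=\sum_{n\le N}\lambda_n(\tau)+o(\tau^{N/4}),\label{exp-l}\\
u(x,y)&=\p_z\Psi^N\big(\tau,y+\Delta^N(\tau)\big)+o\big((\xi+y)^{N-1}\big),\label{exp-u}
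\end{align}
as $(\tau,y)\to0$ with $\tau,y\ge0$. If $c\ne0$, then \eqref{exp-l} may be differentiated any number of times.
\end{theorem}

The next result explains the role of the undetermined constants.

\begin{theorem}\label{thm:const}
Fix $u_E$ and $x^*\in(0,X)$.

(i) Two solutions as in Theorem \ref{thm:main} with the same sequence $c$ have the same profile $u(x^*,\cdot)$ on $\R_+$. If $\int_0^\infty(u_E(0)-u_0)\,dy<\infty$ for one of them, the two solutions coincide.

(ii) Let $c\ne0$ be admissible and let $J\ge1$. There is a smooth datum satisfying \eqref{H} at some station $x_1<x^*$ whose solution separates at $x^*$ and has $c_1,\dots,c_J$ as its first $J$ constants.
\end{theorem}

Finally we make the expansion explicit, and apply it in the setting of \cite{DM}.

\begin{theorem}\label{thm:explicit}
(i) In Theorem \ref{thm:main}, assume that $c_1=C^2$ with $C>0$. Then, for some reals $b_5,b_6,b_7$,
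\begin{align*}
\lambda&=C\tau^{1/2}+\kappa_1C^2\tau^{3/4}+\kappa_2C^3\tau+\kappa_3C^4\tau^{5/4}+\kappa_4C^5\tau^{3/2}\log\tau+O(\tau^{3/2}),\\
u(x^*,y)&=\frac{y^2}2-\frac{C^2}{48}y^4+b_5y^5+b_6y^6+b_7y^7+\frac{\kappa_4C^6}{560}\,y^8\log y+O(y^8).
\end{align*}
The constants $\kappa_i$ depend neither on $u_0$ nor on $P$. They satisfy
\begin{gather*}
\kappa_1=\frac{2^{19/4}\pi^{3/2}}{5\,\Gamma(1/4)^3}\approx0.628788,\qquad
\kappa_2=\Big(\frac{35\sqrt2}{32}-\frac12\Big)\kappa_1^2\approx0.413876,\\
\kappa_3=\frac{25}{224}\,2^{5/4}\sqrt\pi\,\Gamma(3/4)-\kappa_1\kappa_2\approx0.316312,\qquad -0.01<\kappa_4<-0.003 .
\end{gather*}

(ii) Let $P\equiv1$, $u_E=\sqrt{2(X-x)}$. For every $u_0$ satisfying \eqref{H}, the solution separates and $c\ne0$. If $u_0''\le1$, then $c_1>0$, so that (i) applies.
\end{theorem}

\begin{remark}
\begin{itemize}
\item The data of \cite[Theorem 1]{DM} satisfy \eqref{H} and $u_0''\le1$. Hence the equivalent found there extends to a complete expansion, and the other hypotheses of that theorem are not needed for it.
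\item If $k$ is even, the formal solution is a power series in $(\tau,z)$, and $\lambda$ is $C^\infty$ up to $x^*$.
\item The series are asymptotic, and nothing is claimed about their convergence. When $P$ is not constant we do not exclude the case $c=0$, in which $\lambda$ vanishes to infinite order. Theorems \ref{thm:main} and \ref{thm:const}(i) include this case.
\end{itemize}
\end{remark}

The proof uses neither modulation nor a bootstrap. A comparison between $u_{yy}-P$ and $u_y$ shows that every separating solution is close to $y^2/2$ at the self-similar scale. The difference between the solution and an approximate solution then satisfies a linear equation close to a fixed model. Each polynomial solution of the model produces one constant $c_j$.

\section{Strategy of proof}

\subsection{Change of variables and a priori bounds}

We use the von Mises variables $\psi=\int_0^yu$, $w=u^2$. For any smooth $u$ which is positive for $y>0$, we have $w_\psi=2u_y$, $\sqrt w\,w_{\psi\psi}=2u_{yy}$ and
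\begin{equation}\label{vM}
\cN(w):=w_x-\sqrt w\,w_{\psi\psi}+2P=2\big(\psi_y\psi_{xy}-\psi_x\psi_{yy}-\psi_{yyy}+P\big).
\end{equation}
So \eqref{P} reads $\cN(w)=0$. The right-hand side is unchanged by an $x$-dependent shift of $y$ (Prandtl's transposition). Set
\[
r=(6\psi)^{1/3},\qquad \rho=\max(\xi,r),\qquad Q_\theta=\{\tau>0,\ r>0,\ \rho\le\theta\}.
\]
We regard functions of $(x,\psi)$ also as functions of $(\tau,r)$, and call $\rho=0$ the \emph{corner}. We say that $f=o(\xi^m)$ \emph{on rays} if $\xi^{-m}f(\xi^4,\eta\xi)\to0$ as $\xi\to0$, for each fixed $\eta>0$.

The transform of the profile $\lambda y+y^2/2$, $\lambda\ge0$, is
\begin{equation}\label{Theta}
W_\lambda=\frac{r^4}4\,\Theta(\lambda/r),\qquad \Theta>1\text{ on }(0,\infty),\qquad \Theta(s)=1+2s^2-\tfrac83s^3+O(s^4),
\end{equation}
and $0<\psi\p_\psi W_\lambda/W_\lambda\le4/3$. Hence, for a profile with $u(0)=0$ and $u'(0)=\lambda\ge0$,
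\begin{equation}\label{compare}
|u''-1|\le\eps\le\tfrac12\text{ on }[0,y]\quad\Longrightarrow\quad y\le2r\ \text{ and }\ w=(1+O(\eps))W_\lambda\ \text{ at }\psi(y).
\end{equation}
Let $\cS$ be the class of transforms $w$ of functions $u$, defined near the corner and smooth for $\tau,y>0$, such that
\[
u_{|y=0}=0,\qquad 0\le\lambda:=\p_yu_{|y=0}\le C\tau^{1/3},\qquad u_{yy}=1+O(\xi+y).
\]
For such functions $\rho\simeq\xi+y$, $w\le C\psi$ and $w=(1+O(\rho))W_\lambda$.

\begin{proposition}\label{prop:S}
Under the assumptions of Theorem \ref{thm:main}, $w\in\cS$, and $w$ extends continuously to $x=x^*$.
\end{proposition}

\subsection{Construction of approximate solutions}

The model operator, which we use in the variable $z$ or $r$, is
\[
H=\p_z^2+\frac{z^2}2\p_\tau .
\]
With $t=z^4/(32\tau)$ and $L_j^{(\alpha)}$ the Laguerre polynomials, set
\[
h_j=\tau^jz\,\frac{L^{(1/4)}_j(t)}{L_j^{(1/4)}(0)}:\qquad h_0=z,\quad h_1=\tau z-\frac{z^5}{40},\quad h_2=\tau^2z-\frac{\tau z^5}{20}+\frac{z^9}{2880},\quad\dots
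\]
Then $Hh_j=0$, $\p_\tau h_j=jh_{j-1}$, and $h_j(1,\cdot)$ changes sign exactly $j$ times on $(0,\infty)$. These modes correspond to the polynomial complementary functions of \cite{Go}, and they are also used in \cite{DGIM}.

The first equation of \eqref{formal} has a unique power series solution $\Psi^0$ which is $O(z^3)$. Its terms have degrees $n\equiv3\pmod4$. The formal solution attached to $c=0$ is $(\Psi^0,0)$.

\begin{proposition}\label{prop:formal}
Let $c\neq0$ be admissible. There is a unique formal solution such that $\Psi_n=\Psi^0_n$ for $n\le4k$, the first term of $\Delta$ is $\sqrt{c_k}\,\tau^{k/2}$, and
\begin{equation}\label{normal}
\p_z\Psi_{4j+1}(1,0)=-c_j/2,\qquad \p_z^2\Psi_{4j+2}(1,0)=0\qquad(j\ge1).
\end{equation}
Its wall shear has the form \eqref{shear}. For $j>k$, adding $d$ to $c_j$ adds $d\,\tau^{j-k/2}/(2\sqrt{c_k})$ to the wall shear, up to terms of higher degree. If $k$ is even, all $\Psi_n$ and $\Delta_n$ are polynomials.
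\end{proposition}

\begin{proposition}\label{prop:app}
For $c$ admissible and $N$ large, there is a function $u^{c,N}$ whose transform $w^{c,N}$ belongs to $\cS$, with the following properties.

(a) $u^{c,N}=\p_z\Psi^N(\tau,y+\Delta^N)+O(\rho^{N-1})$, and its wall shear is $\sum_{n\le N-2}\lambda_n+o(\xi^{N-2})$.

(b) $\cN(w^{c,N})=O(\rho^{N-3})$. For $\tau>0$, $u^{c,N}$ is smooth up to the wall and $\p_y^2u^{c,N}-P=O(y^2)$.

(c) If $c'$ is admissible, $c_i'=c_i$ for $i<j$, and $N,N'$ are large, then
\begin{equation}\label{dep}
w^{c',N'}-w^{c,N}=\tfrac12(c_j'-c_j)\,rh_j+o(\xi^{4j+2})\quad\text{on rays.}
\end{equation}
\end{proposition}

\subsection{Error estimates}

For two positive functions $w_1,w_2$ we have $L(w_1-w_2)=\cN(w_1)-\cN(w_2)$, where
\begin{equation}\label{L}
L=\p_x-A\p_\psi^2-B,\qquad A=\sqrt{w_1},\qquad B=\frac{\p_\psi^2w_2}{\sqrt{w_1}+\sqrt{w_2}} .
\end{equation}
Write $A=ar^2/2$ and $B=4b/r^4$. If $a=b=1$, then $L(rg)=-2Hg/r$. For $\eps\le1/100$, let $\cO(\eps)$ be the class of operators $\p_x-A\p_\psi^2-B$ with continuous coefficients on $Q_1$ such that
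\begin{equation}\label{O}
a\ge1-\eps,\qquad 0\le b\le1+\eps,\qquad |a-1|+|b-1|\le\eps\,a\,\rho^{2/3}r^{-1/2}.
\end{equation}
Near the wall, $a$ may be unbounded. The class is stable under the rescalings $(\tau,r)\mapsto(\mu^4\tau,\mu r)$, $\mu\le1$. We measure solutions and sources by
\[
\|\delta\|_\sigma=\sup_{Q_1}\frac{|\delta|}{r^{3/2}\rho^{\sigma-3/2}},\qquad
[f]_\sigma=\sup_{Q_1}\frac{|f|}{a\,r^{-5/2}\rho^{\sigma-3/2}},
\]
and omit the index when $\sigma=3/2$.

\begin{proposition}\label{prop:lin}
Let $\sigma>2$, $\sigma\notin4\N+2$. There are $\eps_\sigma,C>0$ such that for $L\in\cO(\eps)$, $\eps\le\eps_\sigma$, the following holds.

(a) For each $j\ge0$ with $4j+2<\sigma$, there is a solution of $Lv_j=0$ with $\|v_j-rh_j\|_{4j+2+1/6}\le C\eps$.

(b) If $\|\delta\|+[L\delta]_\sigma<\infty$, there are unique numbers $d_j=d_j(\delta)$ such that $\|\delta-\sum_{4j+2<\sigma}d_jv_j\|_\sigma$ is finite, and
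\begin{equation}\label{lin}
\Big\|\delta-\sum d_jv_j\Big\|_\sigma+\sum|d_j|\le C\big(\|\delta\|+[L\delta]_\sigma\big).
\end{equation}
\end{proposition}

\begin{corollary}\label{cor}
Let $w_1,w_2\in\cS$. After rescaling $Q_{\rho_0}$ to $Q_1$, with $\rho_0$ small, the operator \eqref{L} belongs to $\cO(C\rho_0^{1/6})$. Assume moreover that $j\ge1$, that $\cN(w_1)-\cN(w_2)=O(\rho^{4j-1})$, and that $w_1-w_2=o(\xi^{4j-2})$ on rays. Then
\[
w_1-w_2=d\,rh_j+o(\rho^{4j+2})
\]
for some $d\in\R$. If $d=0$, then $w_1-w_2=O(\rho^{4j+3})$.
\end{corollary}

\begin{proof}
Let $a_i=2\sqrt{w_i}/r^2$, so that $a=a_1$ and $b=2(1+O(\rho))/(a_2(a_1+a_2))$. By \eqref{Theta}, $a_i\ge1-C\rho$. If $r\ge\rho^{4/3}$, then $|a_i-1|\le C(\rho+\rho^{8/3}r^{-2})\le C\rho^{2/3}r^{-1/2}$. If $r\le\rho^{4/3}$, then $\rho^{2/3}r^{-1/2}\ge1$. In both cases $|a-1|+|b-1|\le Ca\rho^{2/3}r^{-1/2}$, which gives the first claim. Now apply Proposition \ref{prop:lin} with $\sigma=4j+3$. The assumption on rays forces $d_0=\dots=d_{j-1}=0$.
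\end{proof}

\subsection{Induction argument}

We now deduce Theorem \ref{thm:main} from these statements.

\emph{First step: choice of the constants.} We construct $c_1,c_2,\dots$ so that
\begin{equation}\label{Ij}
w-w^{c,N}=o(\xi^{4j+2})\quad\text{on rays}
\end{equation}
for every admissible $c$ beginning with $c_1,\dots,c_j$ and every large $N$. For $j=0$ this holds because both terms are $O(\xi^4)$. Suppose it holds for $j-1$, and take $c=(c_1,\dots,c_{j-1},0,0,\dots)$. Corollary \ref{cor} defines a number $c_j$ by
\[
\delta:=w-w^{c,N}=\tfrac12c_j\,rh_j+o(\rho^{4j+2}).
\]
By \eqref{dep}, $c_j$ does not depend on $N$, and \eqref{Ij} follows provided $(c_1,\dots,c_j,0,\dots)$ is admissible.

So assume that $c=0$ and $c_j<0$. Let $M=4j+1$ and $N\ge4M+3$. Consider the region $\{0<r<\eta\xi,\ \tau<\tau_1\}$, with $\eta$ and then $\tau_1$ small. There $|L\delta|\le C\tau^M$, and inequality \eqref{power} below gives
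\[
L(\tau^Mr^{3/2})\ge\tau^Mr^{-5/2}\Big(\frac a3-M\eta^4\Big)\ge\frac16\tau^Mr^{-5/2}.
\]
Also $L(\tau^j\psi)\le0$. On $r=\eta\xi$ we have $\delta+\tau^j\psi<0$, since $h_j(1,\eta)>0$ and $\tau^j\psi=O(\xi^{4j+3})$. The maximum principle yields
\[
\delta+\tau^j\psi\le K\tau^Mr^{3/2}
\]
for some $K$. On the other hand $\delta\ge-C\rho r^4$, because $\Theta\ge1$ and $w^{0,N}$ has zero wall shear. At $r=\tau^j$ we obtain $\tau^{4j}/6\le K\tau^{4j+1}+C\tau^{4j+1/4}$, which is false for small $\tau$.

\emph{Second step: return to the physical variables.} Let $c$ be the full sequence, and fix $M\ge8$. By \eqref{Ij} and Corollary \ref{cor},
\begin{equation}\label{flat}
w-w^{c,N}=O(\rho^{4M})\qquad\text{for $N$ large.}
\end{equation}
Both functions are at least $r^4/8$, and $y=\int_0^\psi w^{-1/2}d\psi$ with $d\psi=r^2dr/2$. The two heights associated with the same $\psi$ therefore differ by at most
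\[
C\int_0^\infty\min(1,\rho^{4M}s^{-4})\,ds\le C\rho^M .
\]
The two velocities differ by $O(\rho^{2M})$, and $\p_yu^{c,N}$ is bounded. Hence $u-u^{c,N}=O((\xi+y)^M)$. By dominated convergence, $u$ has a limit as $\tau\to0$, which satisfies the same bound. Since the second $y$-derivatives are bounded, Taylor's formula at $y=\xi^{M/2}$ shows that the wall shears differ by $O(\xi^{M/2})$.

As $M$ is arbitrary, \eqref{exp-l} and \eqref{exp-u} follow by discarding the terms of higher degree. By Proposition \ref{prop:formal}, \eqref{exp-l} determines $c$.

\emph{Third step: derivatives.} Let $c\ne0$, so that $\lambda\sim C\tau^{k/2}$. For $x'$ close to $x^*$ and $\mu=\lambda(x')$, the function $\mu^{-4}w(x'+\mu^4x,\mu^3\psi)$ satisfies the assumptions of Lemma \ref{lem:smooth} uniformly in $x'$. Thus $|\lambda^{(j)}|\le C_j\lambda^{1-4j}$. The $j$-th derivative of the remainder in \eqref{exp-l} is then $O(\tau^{-m_j})$, with $m_j$ independent of $N$. Interpolating on $[\tau,2\tau]$, with $N$ large, gives the last assertion.\qed

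\subsection{Organization of the paper}

Propositions \ref{prop:S}, \ref{prop:formal}--\ref{prop:app} and \ref{prop:lin} are proved in Sections \ref{sec:max}, \ref{sec:formal} and \ref{sec:lin} respectively. Section \ref{sec:const} contains the proofs of Theorems \ref{thm:const} and \ref{thm:explicit}(ii). Two facts about the wall before separation are proved in Appendix \ref{app:wall}, and Theorem \ref{thm:explicit}(i) in Appendix \ref{app:coef}.

\subsubsection*{Conventions}
In estimates, $C$ denotes a constant that may change from line to line, and $f\simeq g$ means $C^{-1}g\le f\le Cg$. Solutions of linear equations belong to $W^{2,1}_{p,\rm loc}$ for all $p<\infty$. Away from the wall we use the standard theory of uniformly parabolic equations: maximum principles, and H\"older, $W^{2,1}_p$ and Schauder estimates \cite{Li}.

\section{Supersolutions and pointwise estimates}\label{sec:max}

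\subsection{The maximum principle before separation}

\begin{lemma}\label{lem:wall}
Let $L=\p_x-A\p_\psi^2-B$, with $A\ge K^{-1}\min(\psi,1)^{1/2}$ and $|B|\le K\min(\psi,1)^{-7/6}$.

(i) On any subdomain of $[x_1,x_2]\times\R_+$, a subsolution which is bounded above, continuous up to the boundary and nonpositive on the parabolic boundary is nonpositive.

(ii) If $v$ is continuous on $[-1,0]\times[0,1]$ and vanishes for $\psi=0$, then
\[
|v(0,\psi)|\le C_K\,\psi\,(\sup|v|+\sup|Lv|),\qquad
|v(0,\psi)|\le C_K\,\psi^{1/2}(\sup|v|+\sup|\psi Lv|).
\]
\end{lemma}

\begin{proof}
Let $\zeta=e^{K'x}(1+\psi^{1/4})$. For small $\psi$, the term $-A\p_\psi^2\psi^{1/4}\ge C^{-1}\psi^{-5/4}$ dominates $|B|$. Hence $L\zeta>0$ everywhere if $K'$ is large. Since $\zeta$ is bounded below and tends to infinity with $\psi$, (i) follows by dividing by $\zeta$.

For $\psi\le\psi_K$ small we have $L(\psi-\psi^{5/4})\ge C^{-1}\psi^{-1/4}$, $L\psi^{1/2}\ge C^{-1}\psi^{-1}$ and $L(x^2\zeta)\ge-C$. To get (ii), decrease $\psi_K$ and compare $\pm v$ on $[-1,0]\times[0,\psi_K]$ with multiples of $x^2\zeta+\psi-\psi^{5/4}$ and of $x^2\zeta+\psi^{1/2}$.
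\end{proof}

By Proposition \ref{prop:Ol}, the lemma applies for $x\le\bar x<x^*$ to the linearized operator
\[
\mathcal L=\p_x-\sqrt w\,\p_\psi^2-\frac{w_{\psi\psi}}{2\sqrt w}.
\]
The function $w_x=2(u_{yy}-P)=2(uu_x+vu_y)$ is bounded and continuous there, and vanishes on the wall.

\subsection{Proof of Proposition \ref{prop:S}}

The function $D=u_E^2-w\ge0$ solves $D_x=\sqrt w\,D_{\psi\psi}$, and $D(0,\psi)\to0$ as $\psi\to\infty$. By comparison, $D\le\eps+C_\eps e^{u_E(0)x-\psi}$ for every $\eps>0$. So $w$ is bounded below for large $\psi$, uniformly in $x<x^*$, and is smooth there up to $x=x^*$. Fix such a large value $\psi_1$, and fix $x_1\in(0,x^*)$. By the strong maximum principle, $w_\psi$ has a positive lower bound on $\{x_1\}\times[0,\psi_1]$ and on $[x_1,x^*]\times\{\psi_1\}$.

Differentiating the equation, we find
\[
\mathcal Lw_\psi=0,\qquad \mathcal Lw_x=-2P',\qquad \mathcal L(\psi w_\psi-4w)=8P .
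\]
Choose $K$ with $4KP\ge|P'|$ on $[0,x^*]$. Then $(M+K\psi)w_\psi-4Kw\pm w_x$ are supersolutions. For $M$ large they are nonnegative on the parabolic boundary of $[x_1,x^*)\times[0,\psi_1]$. By Lemma \ref{lem:wall}, in this rectangle,
\begin{equation}\label{key}
|w_x|\le Cw_\psi,\qquad\text{that is,}\qquad |u_{yy}-P|\le Cu_y .
\end{equation}

Gronwall's lemma gives $u_y\le C(\lambda+y)$ for small $y$, so that $u_{yy}=1+O(\tau+\lambda+y)$. By \eqref{compare},
\[
w=(1+O(\tau+\lambda+r))W_\lambda .
\]
Together with monotonicity, this bounds $w$ below on $\{\psi\ge\psi'\}$ for each $\psi'>0$. Hence $w$ is smooth on $(0,x^*]\times(0,\infty)$. Since $\lambda\to0$, we get $w(x^*,\psi)=(1+O(r))r^4/4$.

Finally, \eqref{key} implies $w(x,\psi)\le w(x^*,\psi+C\tau)$ near the corner. At $r=\lambda(x)$ this reads
\[
(1+o(1))\,\Theta(1)\lambda^4\le(\lambda^3+6C\tau)^{4/3}.
\]
As $\Theta(1)>1$, we conclude that $\lambda\le C\tau^{1/3}$. Thus $w\in\cS$.\qed

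\section{Formal and approximate solutions}\label{sec:formal}

\subsection{The model operator}

\begin{lemma}\label{lem:model}
Let $Hg=0$ and $|g|\le r^{1/2}$ in $Q_1$. Then $g$ is smooth on the closure of $Q_{1/2}$, with universal bounds on all derivatives. Its Taylor series at the corner has the form $\sum d_jh_j$.
\end{lemma}

\begin{proof}
Mollify $g$ in $\tau$, by averaging over larger values of $\tau$. We may thus assume that all $\p_\tau^ig$ are $O(r^{1/2})$. By the equation, $g$ is then smooth up to $r=0$. Let $\zeta=\zeta_1(\tau)\zeta_2(r)$, where the $\zeta_i$ are cut-off functions equal to $1$ near $0$. Multiply the equation by $\zeta^2g$, then by $\zeta^2g_\tau$. The terms at $\tau=0$ have the good sign, and we get for $\theta<\theta'<1$
\[
\iint_{Q_\theta}g_r^2\le C\iint_{Q_{\theta'}}r^2g^2,\qquad
\iint_{Q_\theta}r^2g_\tau^2\le C\iint_{Q_{\theta'}}g_r^2 .
\]
The same holds for each $\p_\tau^ig$. By iteration all $\p_\tau^ig$ are bounded, and the equation bounds the other derivatives. Finally, the coefficients of the Taylor series $\sum g_i(\tau)r^i$ satisfy $g_0=g_2=g_3=0$ and $2(i+4)(i+3)g_{i+4}=-g_i'$. They are determined by $g_1$, and $d_j=g_1^{(j)}(0)/j!$.
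\end{proof}

Let $U$ be Tricomi's confluent hypergeometric function, and set
\[
\mathcal U_\nu=\tau^{\nu/4}\,U(-\nu/4,3/4,t),\qquad t=z^4/(32\tau).
\]
We use the following classical facts \cite[Chapter 13]{NIST}. Kummer's equation gives $H\mathcal U_\nu=0$. The function $U(-\nu/4,3/4,t)$ is entire in $(\nu,t^{1/4})$, with value $\Gamma(1/4)/\Gamma((1-\nu)/4)$ at $t=0$. Its product with $t^{-\nu/4}$ is smooth in $1/t\in[0,\infty)$, entire in $\nu$, and equal to $1$ at $t=\infty$. In particular $\p_\nu^m\mathcal U_\nu|_{\nu=n}\in\cH_n$ for all $m$.

\begin{lemma}\label{lem:H}
Let $n\ge4$, $S\in\cH_{n-2}$ and $\beta\in\cT_n$. There is $g\in\cH_n$ with $Hg=S$ and $g_{|z=0}=\beta$. It is unique, except when $n=4j+1$, in which case it is unique up to multiples of $h_j$.
\end{lemma}

\begin{proof}
An element of $\cH_n$ is a finite sum $\xi^n\sum f_m(\eta)\log^m\xi$, with $\eta=z/\xi$. It is also a finite sum $z^n\sum\tilde f_m(\tau/z^4)\log^mz$. The profiles $f_m,\tilde f_m$ are smooth on $[0,\infty)$.

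The relations $g_\tau=2z^{-2}(S-g_{zz})$ and $g_{|\tau=0}=0$ determine a Taylor series in $\tau$. Its $i$-th coefficient lies in $z^{n-4i}\R[\log z]$, with degree in $\log z$ bounded independently of $i$. By Borel's lemma in the variable $\tau/z^4$, it is the Taylor series of an element of $\cH_n$. So we may assume that $S$ is flat on $\tau=0$, which means that its profiles in $\eta$ are Schwartz functions. Now
\[
H(\xi^nf\log^m\xi)=\xi^{n-2}\Big(H_nf\,\log^m\xi+\frac m8\eta^2f\log^{m-1}\xi\Big),\qquad
H_n=\p_\eta^2-\frac{\eta^3}8\p_\eta+\frac{n\eta^2}8 .
\]
If $s$ is Schwartz, the equation $H_nf=s$ has a Schwartz solution. Indeed, with $q=\mathcal U_n(1,\cdot)$, take for large $\eta$
\[
f(\eta)=q(\eta)\int_\eta^\infty\frac{e^{\eta_1^4/32}}{q(\eta_1)^2}\int_{\eta_1}^\infty q(\eta_2)s(\eta_2)e^{-\eta_2^4/32}\,d\eta_2\,d\eta_1,
\]
and continue $f$ down to $\eta=0$ by the ODE. Descending induction on $m$ then solves $Hg=S$.

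The traces of the functions $\p_\nu^m\mathcal U_\nu|_{\nu=n}$ span $\cT_n$, because $1/\Gamma((1-\nu)/4)$ vanishes at most to first order at $\nu=n$. We use them to adjust the boundary value. By Lemma \ref{lem:model}, the difference of two solutions is smooth at the corner. It therefore equals the part of degree $n$ of its Taylor series.
\end{proof}

The linearization of \eqref{formal} at $z^3/6$ is $\cA\Phi=\Phi_{zzz}+\frac{z^2}2\Phi_{\tau z}-z\Phi_\tau$, and
\begin{equation}\label{AH}
z\,\cA\Phi=H(z\Phi_z-2\Phi).
\end{equation}
Let $\phi_j=-\tau^jz+\cdots$ be the polynomial in $\cH_{4j+1}$ such that $z\p_z\phi_j-2\phi_j=h_j$.

\begin{lemma}\label{lem:A}
Let $n\ge4$, $f\in\cH_{n-3}$ and $\beta\in\cT_n$. There is $\Phi\in\cH_n$ with $\cA\Phi=f$ and $\Phi_{|z=0}=\beta$. It is unique up to multiples of $\phi_j$ if $n=4j+1$, unique up to multiples of $\tau^jz^2$ if $n=4j+2$, and unique otherwise. If $f$ and $\beta$ are polynomials, so is $\Phi$.
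\end{lemma}

\begin{proof}
Let $g\in\cH_n$ solve $Hg=zf$ with trace $-2\beta$. We must solve $z\Phi_z-2\Phi=g$. The operator $z\p_z-2$ maps each space $z^m\R[\log z]$ onto itself. As above, this reduces the problem on $\{z>0\}$ to a right-hand side $\tilde g$ which is flat on $\tau=0$, and then $-z^2\int_z^\infty\tilde g\,z^{-3}dz$ is a solution. The resulting $\Phi$ is smooth up to $z=0$ for $\tau>0$, since $Hg=zf$ gives $g_{zz}(\tau,0)=0$.

The kernel is given by Lemma \ref{lem:H} and the fact that a function $\gamma(\tau)z^2$ in $\cH_n$ is a polynomial. If the data are polynomials, the power series solution with Cauchy data $(\beta,0,0)$ on $z=0$ terminates, by homogeneity.
\end{proof}

\subsection{Proof of Proposition \ref{prop:formal}}

Let $P_{[m]}$ be the Taylor term of $P$ of degree $m$ in $\xi$. The part of degree $n-3$ of the first equation of \eqref{formal} is
\begin{equation}\label{rec1}
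\cA\Psi_n=P_{[n-3]}+\sum_{l+m=n+3,\ l,m\ge4}\big(\p_\tau\Psi_l\,\p_z^2\Psi_m-\p_z\Psi_l\,\p_\tau\p_z\Psi_m\big).
\end{equation}
The wall conditions are sums of products $\p_z^i\Psi_m(\tau,0)\Delta_{l_1}\Delta_{l_2}\cdots$, with all $l_p\ge2k$. Such a product vanishes if $i\le2$ and $m\le4k$.

The first wall condition and \eqref{normal} force $\Psi_{4k+1}=\frac12c_k\phi_k$. The second wall condition starts in degree $4k$, where it reads $\Delta_{2k}^2=c_k\tau^k$ and is satisfied. For $n>4k+1$, take the part of degree $n$ of the first condition and the part of degree $n-1$ of the second. They have the form
\begin{equation}\label{rec2}
\Psi_n(\tau,0)=\beta_n,\qquad \Delta_{2k}\Delta_{n-2k-1}+\p_z\Psi_n(\tau,0)=\gamma_n .
\end{equation}
A count of degrees, using $2k\ge2$, shows that $\beta_n\in\cT_n$ and $\gamma_n\in\cT_{n-1}$ involve only the $\Psi_m$ with $m<n$ and the $\Delta_l$ with $l<n-2k-1$. Hence Lemma \ref{lem:A} and \eqref{normal} determine $\Psi_n$, and then \eqref{rec2} determines $\Delta_{n-2k-1}$. If $k$ is even, every step produces polynomials.

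The difference $\lambda_l-\Delta_l$ involves only the $\Psi_m$ with $m\le l+2$ and the $\Delta_{l'}$ with $l'<l$. It vanishes for $l\le2k$, which gives \eqref{shear}. Adding $d$ to $c_j$ leaves the $\Psi_n$ with $n\le4j$ unchanged and adds $\frac d2\phi_j$ to $\Psi_{4j+1}$. The effect on the wall shear is read from \eqref{rec2}.\qed

\subsection{Proof of Proposition \ref{prop:app}}

By \eqref{formal}, a formal solution also satisfies $\p_z^3\Psi(\tau,\Delta)=P$ and $\p_z^4\Psi(\tau,\Delta)=0$. Let $N\ge8$, and $N\ge4k+1$ if $c\ne0$. For small $\tau$ we have $\Delta^N\ge0$. Define $u^{c,N}=\p_y\psi^N$, where
\[
\psi^N(\tau,y)=\Psi^N(\tau,y+\Delta^N)-\sum_{i\in\{0,1,3,4\}}e_i(\tau)y^i .
\]
The $e_i$ are chosen so that $\psi^N=\p_y\psi^N=\p_y^3\psi^N-P=\p_y^4\psi^N=0$ on $y=0$. The formal solution satisfies these four relations, and $\Delta^N/\xi$ is a polynomial in $\xi$ and $\log\xi$ which is $O(\xi)$. Taylor's formula in $z/\xi$ therefore gives
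\[
|e_i|+\tau|e_i'|=O(\xi^{N-i}).
\]
This proves (a). Since $\Psi_4=0$, it also shows that $w^{c,N}\in\cS$.

We compute the right-hand side of \eqref{vM} in the variable $z$. By \eqref{rec1}, the terms left by $\Psi^N$ have degree at least $N-2$. Those containing the $e_i$ are $O(\rho^{N-3})$. This proves (b).

In (c), the two stream functions, as functions of $z$, differ by $\frac d2\phi_j+o(\xi^{4j+1})$ for $z\simeq\xi$, where $d=c_j'-c_j$. This relation may be differentiated in $z$. At fixed $\psi$ on a ray, we have $z\sim r$, and the two values of $z$ differ by $-d\,\phi_j/z^2+o(\xi^{4j-1})$. To leading order, the two values of $w$ thus differ by $\frac d2(z^2\p_z\phi_j-2z\phi_j)=\frac d2zh_j$.\qed

\section{Linear estimates at the separation point}\label{sec:lin}

We prove Proposition \ref{prop:lin} by compactness and iteration, following the scheme of Caffarelli \cite{Ca}.

\subsection{Barriers}

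We have $Lr^\beta=(2\beta(3-\beta)a-4b)\,r^{\beta-4}$. Wherever $a\ge0.99$ and $0\le b\le1.01$, it follows that
\begin{equation}\label{power}
Lr^\beta\ge\tfrac13\,a\,r^{\beta-4}\qquad\text{for }\tfrac43\le\beta\le\tfrac53 .
\end{equation}
Dividing by $r^{4/3}$, we see that the maximum principle holds for functions that are $O(r^{3/2})$, with no other condition at the wall.

If $L\in\cO(\eps)$ and $[f]<\infty$, we can solve $LV=f$ on $\{r\ge1/n\}$ with zero data and let $n\to\infty$. By \eqref{power}, this produces a solution on $Q_1$ with $\|V\|\le3[f]$. Moreover, \eqref{O} and $Hh_j=0$ give
\begin{equation}\label{Lh}
[L(rh_j)]_{4j+2+1/6}\le C_j\eps .
\end{equation}

\subsection{One step of the iteration}

Below, sums are over the $j\ge0$ with $4j+2<\sigma$.

\begin{lemma}\label{lem:step}
There are $\theta\in(0,\frac12)$ and $\eps_0,C_0>0$, depending only on $\sigma$, with the following property. If $L\in\cO(\eps_0)$, $\|\delta\|\le1$ and $[L\delta]\le\eps_0$, then there are numbers $|d_j|\le C_0$ such that
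\[
\Big|\delta-\sum d_j\,rh_j\Big|\le\tfrac12\theta^{\sigma-3/2}r^{3/2}\quad\text{in }Q_\theta .
\]
\end{lemma}

\begin{proof}
Suppose first that $a=b=1$ and $L\delta=0$. Lemma \ref{lem:model} bounds the left-hand side by $Cr^2\rho^{m-2}$, where $m$ is the first element of $4\N+2$ above $\sigma$. We fix $C_0$ and $\theta$ so that in this case the conclusion holds with $\frac14$ in place of $\frac12$.

If the lemma were false, there would be counterexamples $L_n,\delta_n$ with $\eps_n\to0$. The coefficients $a_n,b_n$ tend to $1$ uniformly on each set $\{r\ge r_1\}$. By interior estimates, a subsequence of $\delta_n$ converges to a solution $\delta$ of the model with $\|\delta\|\le1$, uniformly on each set $Q_{1/2}\cap\{r\ge r_1\}$.

For $\tau_1\le\frac12$, \eqref{power} shows that
\[
4(\tau-\tau_1)^2r^{3/2}+25r^{5/3}+3\eps_nr^{3/2}
\]
is a barrier for $\pm\delta_n$ on $\{\tau\ge\tau_1\}$. Hence $|\delta_n|\le25r^{5/3}+3\eps_nr^{3/2}$ in $Q_{1/2}$. It follows that $r^{-3/2}(\delta_n-\delta)\to0$ uniformly in $Q_{1/2}$, a contradiction.
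\end{proof}

\subsection{Proof of Proposition \ref{prop:lin}}

We first claim that there is $\eps_1=\eps_1(\sigma)>0$ such that \eqref{lin} holds, for suitable $d_j$, whenever $L\in\cO(\eps_0)$ and the $v_j$ are any functions with
\begin{equation}\label{almost}
\|v_j-rh_j\|_{4j+2}+[Lv_j]_\sigma\le\eps_1 .
\end{equation}
By homogeneity, assume $\|\delta\|\le1$ and $[L\delta]_\sigma\le\eps_0/2$. Starting from $d^0_j=0$, we construct numbers $d_j^n$ such that
\begin{equation}\label{iter}
\Big|\delta-\sum d_j^nv_j\Big|\le\theta^{n(\sigma-3/2)}r^{3/2}\ \text{ in }Q_{\theta^n},\qquad
|d_j^{n+1}-d_j^n|\le C_0\theta^{n(\sigma-4j-2)}.
\end{equation}
The second inequality bounds the $d^n_j$ by a constant depending only on $\sigma$.

At step $n$, consider $\theta^{-n\sigma}(\delta-\sum d_j^nv_j)(\theta^{4n}\tau,\theta^nr)$. Its norm is at most $1$. Its source has norm at most $\eps_0/2+C\eps_1\le\eps_0$. Apply Lemma \ref{lem:step}, and replace each $rh_j$ by $\theta^{-n(4j+2)}v_j(\theta^{4n}\tau,\theta^nr)$. By \eqref{almost} this costs at most $C\eps_1r^{3/2}\le\frac12\theta^{\sigma-3/2}r^{3/2}$, if $\eps_1$ is small. This gives step $n+1$. The $d_j^n$ converge, and \eqref{iter} implies \eqref{lin} for their limits. The claim is proved.

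We now construct $v_j$ by induction on $j$. Let $\sigma_j=4j+2+\frac16$. By \eqref{Lh}, there is a solution of $LV=L(rh_j)$ with $\|V\|+[LV]_{\sigma_j}\le C\eps$. Apply the claim with exponent $\sigma_j$ and the family $v_0,\dots,v_{j-1},rh_j$. We get
\[
V=\sum_{i<j}d_iv_i+d_j\,rh_j+R,\qquad \|R\|_{\sigma_j}+\sum_{i\le j}|d_i|\le C\eps .
\]
Then $v_j=rh_j-R/(1-d_j)$ solves $Lv_j=0$, which proves (a). Part (b) is the claim applied to these exact solutions. The $d_j$ are unique because the $v_j$ have distinct orders, all smaller than $\sigma$.\qed

\section{The free constants}\label{sec:const}

\subsection{Uniqueness: proof of Theorem \ref{thm:const}(i)}

We use three known results. The first two concern smooth solutions of linear uniformly parabolic equations with smooth coefficients, in one space variable, with $x$ as time.
\begin{itemize}
\item[(Z)] If a solution on a rectangle does not vanish on the two lateral sides, then for all times outside a discrete set it has finitely many zeros, all simple \cite{An}.
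\item[(UC)] If a solution on $(x_1,x_2]\times I$ vanishes to infinite order at a point of $\{x_2\}\times I$, it vanishes on this whole segment \cite{EF}. By the equation, this applies when it vanishes on a subsegment.
\item[(BU)] If $f$ is smooth and bounded on $[s_1,s_2]\times\R_+$, $|f_s-f_{RR}|\le C(|f|+|f_R|)$ and $f(s_2,\cdot)=0$, then $f=0$ \cite[Theorem 5.1]{ESS}.
\end{itemize}
The idea of excluding very fast decay by counting zeros goes back to Henry \cite{He} and Angenent \cite{An}.

\begin{proposition}\label{prop:uc}
Let $w_1$ come from a solution as in Theorem \ref{thm:main}. Let $w_2$ come from another one, with the same $u_E$ and $x^*$, or let $P\equiv1$ and $w_2=r^4/4$. If $\delta=w_1-w_2$ is $O(\rho^M)$ for all $M$, then $\delta(x^*,\cdot)=0$ on $\R_+$.
\end{proposition}

\begin{proof}
We have $L\delta=0$, and $L$ satisfies the assumptions of Lemma \ref{lem:wall} for $x\le\bar x<x^*$. This implies Sturm's property: if a solution of $Lf=0$ vanishes on the wall and does not vanish on $\psi=\psi_1$, its number of sign changes in $(0,\psi_1]$ does not increase with $x$. Indeed, by Lemma \ref{lem:wall}(i), each component of $\{f\ne0\}$ in a rectangle reaches the initial side. Points of alternating signs on the final side can be joined to the initial side within these components, and paths of opposite signs cannot cross.

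Assume that $\delta(x^*,\cdot)\not\equiv0$. By (UC), it vanishes on no interval. By Lemma \ref{lem:cauchy} and (UC), the two wall shears do not coincide on any interval $(x,x^*)$; this is obvious if $w_2=r^4/4$. Call a pair $(x_1,\psi_1)$ \emph{good} if
\begin{itemize}
\item $\delta$ does not vanish on $[x_1,x^*]\times\{\psi_1\}$;
\item the zeros of $\delta(x_1,\cdot)$ in $[0,\psi_1]$, including $\psi=0$, are all simple.
\end{itemize}
Let $\delta(x^*,\psi_1)\ne0$. Near a value of $x$ where the wall shears differ, $\delta$ has a fixed sign close to the wall, so (Z) applies. Hence there are good pairs $(x_1,\psi_1)$ with $x_1$ arbitrarily close to $x^*$.

Fix a good pair. By Sturm's property there is an integer $Z$ such that $\delta(x,\cdot)$ has at most $Z$ sign changes in $(0,\psi_1]$ for all $x\in[x_1,x^*)$. Let $v=v_{Z+1}$ be the solution given by Proposition \ref{prop:lin}(a) in a small $Q_{\rho_0}$. Choose a second good pair, with $x_2>x_1$ and $\psi_2<\psi_1$, whose rectangle lies in $Q_{\rho_0/2}$.

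By Lemma \ref{lem:wall}(ii), $|v(x_2,\psi)|\le C\psi$. So for $\eps>0$ small, $\delta+\eps v$ has at most $Z$ sign changes on $\{x_2\}\times(0,\psi_2]$, and does not vanish on $\psi=\psi_2$. It then has at most $Z$ sign changes for all later $x$. But $\xi^{-4Z-6}(\delta+\eps v)$ converges on rays to a nonzero multiple of $\eta\,h_{Z+1}(1,\eta)$, which has $Z+1$ sign changes. This is a contradiction.
\end{proof}

The first assertion of Theorem \ref{thm:const}(i) follows from this and \eqref{flat}. For the second, let $w_1$ be the solution with the integrability property. We work in $\psi\ge1$. The function $q=w_1/u_E^2$ satisfies
\[
q_x=u_E\sqrt q\,q_{\psi\psi}-2Pu_E^{-2}(1-q).
\]
It is bounded below, $q_\psi$ is bounded and nonnegative, and $\int q_\psi\,d\psi\le1$. Integrate the equation against $e^{-\eps\psi}$, integrate by parts and let $\eps\to0$. This shows that $\int_1^\infty(1-q)\,d\psi$ stays bounded up to $x^*$.

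Set $R=\int_1^\psi q^{-1/4}d\psi$. The same integration by parts shows that $R_x$ is bounded. In the variables $s=\int u_E\,dx$ and $R$, the function $\delta$ therefore satisfies the assumptions of (BU) on $[x_1,x^*]$, for every $x_1>0$. So $\delta=0$ for $\psi\ge1$, and then everywhere by (UC).\qed

\subsection{Constant pressure gradient: proof of Theorem \ref{thm:explicit}(ii)}

We first check that separation occurs (compare \cite{MS}). Since $u\le u_E$, we have in von Mises variables
\[
(u_E-u)_x=\tfrac12(u_E^2-w)_{\psi\psi}+u^{-1}-u_E^{-1}\ge\tfrac12(u_E^2-w)_{\psi\psi}.
\]
Let $m(x)=\int_0^\pi(u_E-u)\sin^4\psi\,d\psi$. As $(\sin^4)''\ge-4\sin^4$, we get $m'\ge-4u_E(0)m$. Also $m(0)>0$ and $m\le\pi u_E$. Hence $u_E$ is bounded below on $[0,x^*)$, that is, $x^*<X$.

If $c=0$, then $w^{c,N}=r^4/4$. Proposition \ref{prop:uc} gives $w(x^*,\cdot)=r^4/4$ on $\R_+$, which is impossible since $w$ is bounded.

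Finally let $u_0''\le1$. Since $\mathcal Lw_x=0$, Lemma \ref{lem:wall} gives $w_x\le0$, as in \cite[Lemma 3.2]{DM}. By \eqref{Ij} and \eqref{dep}, $w-r^4/4=\frac12c_k\,rh_k+o(\xi^{4k+2})$ on rays. Hence $h_k$ is nondecreasing in $\tau$. This means $h_{k-1}\ge0$, so $k=1$.\qed

\subsection{Existence: proof of Theorem \ref{thm:const}(ii)}

We may assume $J\ge2k$. Let $\sigma=4J+3$ and $N=\sigma+3$. Set
\[
\bar w=\chi w^{c,N}+(1-\chi)u_E^2,
\]
where $\chi(\psi)$ is a nonincreasing cut-off function with small support, equal to $1$ for $r\le r_1$. For small $\tau$, $\bar w$ is nondecreasing in $\psi$, its wall shear is $\bar\lambda\simeq\tau^{k/2}$, and $f=-\cN(\bar w)$ satisfies $|f|\le C\min(\rho,1)^\sigma$.

We work in the strip $\{0<\tau\le\rho_0^4,\ \psi>0\}$, with constants independent of the small number $\rho_0$. Let $\mathcal C$ be the convex set of continuous functions $\omega$ such that $|\omega|\le\min(\rho,\frac12)\bar w$, with the topology of locally uniform convergence. For $\omega\in\mathcal C$, let $L$ be the operator \eqref{L} with $w_1=\bar w+\omega$ and $w_2=\bar w$. The proof of Corollary \ref{cor} applies uniformly in $\omega$. We denote by $d_0,\dots,d_J$ the functionals of Proposition \ref{prop:lin} on $Q_{\rho_0}$ rescaled to $Q_1$.

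\emph{First step: the linear problem.} For $r\le r_1$ we have $Lr^\sigma\ge-Car^{\sigma-4}$ and \eqref{power}. The coefficient $a$ is bounded for $r\ge\rho_0$, and $A,B$ are bounded for $r\ge r_1$. Treating the zones $r\le\rho_0$ and $r\ge\rho_0$ separately, we find that for $K$ large and $\rho_0$ small,
\[
S=e^{K(1-\tau/\rho_0^4)}\big(r^\sigma+K\rho_0^{\sigma-3/2}r^{3/2}\big)\qquad\text{satisfies}\qquad LS\ge\rho_0^{-4}\rho^\sigma .
\]
Let $V$ solve $LV=f$ with zero data at $\tau=\rho_0^4$. For $0\le i\le J$, let $V_i$ solve $LV_i=0$ with data $\zeta_i(r/\rho_0)$, where $\zeta_i\in C_c^\infty((1,2))$ is chosen below. These solutions are taken bounded and zero on the wall. By comparison,
\[
|V|\le C\rho_0^4S,\qquad |V_i|\le C\rho_0^{-\sigma}S .
\]
In particular \eqref{lin} gives $|d_j(V)|\le C\rho_0^{\sigma+4}$.

Let $\rho_0\to0$, with arbitrary $\omega$. Along a subsequence, the rescaled $V_i$ converges to a function $rg$, and $d_j(V_i)$ converges to some $d_j$. Here $Hg=0$, $g$ vanishes on the wall and grows polynomially, $rg(1,r)=\zeta_i(r)$, and $rg=\sum d_j\,rh_j+O(\rho^\sigma)$. The functions
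\[
h_j^*=r\,\tau^{-j-5/4}L_j^{(1/4)}(t)e^{-t},\qquad t=r^4/(32\tau),
\]
solve the adjoint equation, so $\int r^2gh_j^*\,dr$ does not depend on $\tau$. Letting $\tau\to0$ and using the orthogonality of Laguerre polynomials, we get
\[
d_j=\gamma_j\int r\,\zeta_i(r)\,h_j^*(1,r)\,dr
\]
with universal constants $\gamma_j\ne0$. The $h_j^*(1,\cdot)$ are linearly independent on $(1,2)$. So we can choose the $\zeta_i$ such that the matrix $(d_j(V_i))$ tends to the identity as $\rho_0\to0$, uniformly in $\omega$.

For small $\rho_0$ there is then a unique combination $\delta=V+\sum\alpha_iV_i$ which is $O(\rho^\sigma)$, namely the one with all $d_j(\delta)=0$. It satisfies $|\alpha_i|\le C\rho_0^{\sigma+4}$ and
\begin{equation}\label{small}
|\delta|\le C\rho_0^4\min(\rho,1)^\sigma .
\end{equation}
This follows from \eqref{lin} for $r\le\rho_0$, from the barrier $S$ for $\rho_0\le r\le r_1$, and from the usual maximum principle for $r\ge r_1$.

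\emph{Second step: the fixed point.} If $\bar\lambda\le r\le r_1$, then $\bar w\ge C^{-1}\rho^{8k}$. If $r\le\bar\lambda$, then $\bar w\ge\bar\lambda\psi$. In the latter zone, apply Lemma \ref{lem:wall}(ii) on a rectangle of size $\bar\lambda^4\times\bar\lambda^3$, after rescaling. If necessary, extend $\delta$ and $f$ by zero to $\tau>\rho_0^4$, which is allowed since the data vanish there. We obtain $|\delta|\le C\rho_0^4\rho^\sigma\psi/\bar\lambda^3$. In all zones, therefore,
\[
|\delta|\le C\rho_0^4\min(\rho,1)^{\sigma-8k}\,\bar w .
\]
Since $\sigma\ge8k+3$, the map $\omega\mapsto\delta$ sends $\mathcal C$ to itself for small $\rho_0$. Its image is relatively compact by the H\"older estimates. It is continuous by the $W^{2,1}_p$ estimates, \eqref{small} and the uniqueness of $\delta$. The Schauder--Tychonoff theorem gives a fixed point, and $w=\bar w+\delta$ solves $\cN(w)=0$.

\emph{Conclusion.} At $x_1=x^*-\rho_0^4$, the function $w$ differs from $\bar w$ only where $\rho_0<r<2\rho_0$. There $\bar w_\psi\simeq\rho_0$ and $\delta_\psi=O(\rho_0^{\sigma+1})$. By Proposition \ref{prop:app}(b), the corresponding datum is smooth and satisfies \eqref{H}. By Lemma \ref{lem:wall}(i), its Oleinik solution coincides with $w$ as long as both exist. The wall shear is $(1+O(\xi))\bar\lambda$, so by Proposition \ref{prop:Ol} this solution separates exactly at $x^*$. By \eqref{small}, \eqref{Ij} and \eqref{dep}, its first $J$ constants are $c_1,\dots,c_J$.\qed

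\appendix

\section{Regularity and uniqueness at the wall}\label{app:wall}

Regularity up to the wall has been studied in \cite{GI,WZ}. We need a local version with uniform constants, and include a proof.

\begin{lemma}\label{lem:smooth}
Let $\cN(w)=0$ in $(-2,0]\times(0,2)$, with $K^{-1}\psi\le w\le K\psi$ and $|w_x|\le K$. Assume that $w_x$ is continuous up to the wall and vanishes there. Then $|\p_x^jw|\le C_j\psi$ in $[-1,0]\times(0,1]$, where $C_j$ depends only on $j$, $K$ and bounds for the derivatives of $P$. Moreover $w/\psi$ is smooth in $(x,\sqrt\psi)$ up to the wall, and $u$ is smooth in $(x,y)$.
\end{lemma}

\begin{proof}
We shrink the rectangle slightly at each step. The case $j=1$ is Lemma \ref{lem:wall}(ii), applied to $\mathcal Lw_x=-2P'$. Assume the bounds up to order $j\ge1$, and let $V=\p_x^jw$.

Interior estimates on rectangles of size $\psi^{3/2}\times\psi$ give $|\p_x^mw|\le C_m\psi^{1-3m/2}$ for all $m$. Interpolating with $|V|\le C\psi$ on intervals of length $\psi^2$, we get $|V_x|\le C/\psi$. Differentiating $w_{\psi\psi}=w^{-1/2}(w_x+2P)$ gives
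\[
V_{\psi\psi}=w^{-1/2}(V_x+G),
\]
where $G$ is a polynomial in the derivatives of $P$ and in $\p_x^iw$, $\p_x^iw/w$ for $1\le i\le j$. So the quotient $v=(V(x,\psi)-V(x-h,\psi))/h$ satisfies
\[
|v_x-\sqrt w\,v_{\psi\psi}-Bv|\le C\big(1+|V_x(x-h,\psi)|\big),\qquad |B|+|v|\le C/\psi,
\]
uniformly in $h$. For each $h$, it is continuous and vanishes on the wall.

We bound $v$ by the doubling argument used for Carleson estimates. Suppose that $|v(x,\psi)|=M$ is large, so that $\psi\le C/M$. Apply the second estimate of Lemma \ref{lem:wall}(ii), rescaled, on $[x-R^{3/2},x]\times[0,R]$ with $R=\Lambda\psi$. It gives $M\le C\Lambda^{-1/2}(\sup|v|+1)$. For a fixed large $\Lambda$, this rectangle thus contains a point where $|v|\ge2M$. Repeating the argument, we find that $v$ is unbounded within distance $O(1/M)$ of the first point, which is absurd.

Hence $v$ is bounded uniformly in $h$, and $V_x$ is bounded. The first estimate of Lemma \ref{lem:wall}(ii) now gives $|v|\le C\psi$. This completes the induction.

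Finally, set $s=\sqrt\psi$ and $q=w/\psi$. Integrating the equation from the wall,
\[
q_s(x,s)=4\int_0^1\vartheta^2\big[q^{-1/2}(s^2q_x+2P)\big](x,\vartheta s)\,d\vartheta .
\]
By induction $q$ is smooth. So are $u=s\sqrt q$ and $y=2\int_0^sq^{-1/2}ds$.
\end{proof}

\begin{lemma}\label{lem:cauchy}
If two solutions given by Proposition \ref{prop:Ol}, for the same $P$, have the same wall shear near $x_1>0$, then $\delta=w_1-w_2$ vanishes near $(x_1,0)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:smooth} and scaling, both solutions are smooth up to the wall. The equation determines their Taylor series in $y$ from $\lambda$ and $P$, so $\delta$ is flat on the wall. In the variables $x$ and $R=\int_0^\psi w_1^{-1/4}d\psi\simeq\psi^{3/4}$, it satisfies
\[
|\delta_x-\delta_{RR}|\le C\big(|\delta_R|/R+|\delta|/R^2\big).
\]
Let $\varphi=R+(x-x_1)^2$ and $\Phi=-\beta\varphi-n\log R$, with $\beta\ge1$ and $n\ge2$. Let $f$ be flat on $R=0$, with compact support in $\{R<1\}$, and set $F=e^\Phi f$. Split the conjugated heat operator into its symmetric and antisymmetric parts, and keep the cross term. This gives
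\begin{align*}
\iint e^{2\Phi}(f_x-f_{RR})^2&\ge\iint4\Phi_{RR}F_R^2+\big(4\Phi_R^2\Phi_{RR}-\p_R^4\Phi+\Phi_{xx}\big)F^2\\
&\ge n\iint\frac{F_R^2+\Phi_R^2F^2}{R^2}\ge\frac n3\iint e^{2\Phi}\Big(\frac{f_R^2}{R^2}+\frac{f^2}{R^4}\Big).
\end{align*}
Take $f=\chi(\varphi)\delta$, with $\chi=1$ on $[0,\eps]$, and fix $n$ large enough to absorb the lower order terms. We obtain $\iint_{\varphi<\eps/2}\delta^2\le Ce^{-\beta\eps}$. Now let $\beta\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:explicit}(i)}\label{app:coef}

By Theorem \ref{thm:main}, this is a computation on the formal solution. The first coefficients go back to the formal work \cite{Go,Jo}, and the non-vanishing of the integral behind $\kappa_4$ was observed numerically in \cite{Te}. The scaling $u\mapsto\mu^{-2}u(\mu^4\tau,\mu y)$ multiplies $C$ by $\mu$, so we take $C=1$.

\subsubsection*{The hierarchy in von Mises variables}

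Invert $r^3/6=\Psi(\tau,z)$ degree by degree around $z=r$, and substitute in $w=\Psi_z^2$. This gives $w=r^4/4+rg$, where $g=\sum_{n\ge5}g_n$ and $r^mg_n\in\cH_{n+m}$ for some $m=m(n)$. Up to terms of degree at least $8$, the equation $\cN(w)=0$ reads
\begin{equation}\label{g}
Hg=\tfrac12\cB(g,g)-\frac{20g^3}{r^8}-\frac{3g^2g_\tau}{r^4}+(P-1)\Big(r-\frac{2g}{r^2}\Big),\qquad
\cB(f,g)=\frac{12fg}{r^5}+\frac{(fg)_\tau}r .
\end{equation}

Let $\langle g\rangle_i$ be the coefficient of $r^i$ in the Laurent series at $r=0$. Since $w$ does not depend on the origin of $z$, these series can be computed from the Taylor series at the wall,
\[
\psi=\frac{y^3}6\Big(1+\frac{3\lambda}y+(P-1)+\sum_{i\ge2}q_i(\tau)y^i\Big),
\]
in which the terms $q_iy^i$ have degree at least $2$. Give weight $1$ to $\xi$, and weight $2$ to $y$ and $r$. In the bracket, $\lambda/y$ has weight at least $0$. The subsequent terms have weight at least $4$, and those of weight $4$ carry no logarithm. So $w-W_\lambda$ has weight at least $12$, with no logarithm in weight $12$. By \eqref{Theta},
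\begin{equation}\label{match}
\langle g\rangle_0=-\tfrac23\lambda^3+O(\xi^{10}),\qquad
\langle g\rangle_1=\tfrac12\lambda^2+O(\xi^8),\qquad g_n=O(r^{6-n})\ \text{ as }r\to0 .
\end{equation}
A solution of $Hg=0$ cannot have a pole at $r=0$. Hence the uniqueness part of Lemma \ref{lem:H} applies to the $g_n$, with $\langle g_n\rangle_0$ as boundary value.

\subsubsection*{Degrees 5, 6 and 7}

For $n=6,7$, let $E_n=\mathcal U_n/\mathcal U_n(1,0)$. At $\tau=1$ we have \cite[Chapter 13]{NIST}
\begin{equation}\label{mellin}
D_n:=\p_rE_n(1,0)=2^{-5/4}\frac{\Gamma(-\frac14)\Gamma(\frac{1-n}4)}{\Gamma(\frac14)\Gamma(-\frac n4)},\qquad
\int_0^\infty t^{s-1}e^{-t}E_n\,dt=\frac{\Gamma(s)\Gamma(s+\frac14)\Gamma(\frac{1-n}4)}{\Gamma(\frac14)\Gamma(s+\frac{1-n}4)} .
\end{equation}
Integrals that diverge at $0$ are understood as finite parts. None of the integrands below contains a term $1/t$, so these agree with analytic continuation in $s$.

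Write $P=1+P_1\tau+\cdots$. From \eqref{g} and \eqref{match} we obtain successively
\begin{gather*}
g_5=\tfrac12h_1,\qquad g_6=-\tfrac23E_6,\qquad \kappa_1=-\tfrac23D_6,\\
g_7=-2\kappa_1E_7+\frac{3\tau^2}{4r}+\Big(\frac{P_1}6-\frac{23}{240}\Big)\tau r^3+\mathrm{const}\cdot r^7,\qquad
\kappa_2+\tfrac12\kappa_1^2=-2\kappa_1D_7 .
\end{gather*}
This gives the stated values of $\kappa_1$ and $\kappa_2$.

\subsubsection*{Degrees 8 and 9}

We have $Hg_8=\cB(g_5,g_6)$, and $g_8$ is homogeneous by uniqueness. Next,
\[
Hg_9=\tfrac12\cB(g_6,g_6)-2\kappa_1\cB(g_5,E_7)+\frac{2\tau^3}{r^5}+\frac{\tau^2}{4r}+\mathrm{const}\cdot\tau r^3+\mathrm{const}\cdot r^7 .
\]
The last four terms are the image under $H$ of $\tau^3/(6r^3)$ plus a combination of $\tau r^5$ and $r^9$. Subtract this function from $g_9$, and call the result $\tilde g_9$. By uniqueness, $(\mathcal E-9)g_9=4\kappa_4h_2$ for some number $\kappa_4$. So $\tilde g_9-\kappa_4h_2\log\tau$ is homogeneous. By \eqref{match}, $\lambda_6=\tau^{3/2}(\kappa_4\log\tau+\mathrm{const})$.

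At $\tau=0$, the first logarithm in $g$ is thus $\kappa_4r^9\log r/720$. Since $g=z\Phi_z-2\Phi$ to first order in $\Phi=\Psi-z^3/6$, the first logarithm in $\Psi(0,z)$ is $\kappa_4z^9\log z/5040$. Together with $\Psi_5(0,z)=-z^5/240$, this gives the formula for $u(x^*,y)$.

It remains to evaluate $\kappa_3$ and $\kappa_4$. We use the adjoint solutions
\[
K_-=\tau^{-11/4}L_2^{(-1/4)}(t)e^{-t},\qquad K_+=r\,\tau^{-13/4}L_2^{(1/4)}(t)e^{-t},
\]
and Green's formula
\[
\frac d{d\tau}\int_0^\infty\frac{r^2}2GK\,dr=\int_0^\infty K\,HG\,dr+\langle G_rK-GK_r\rangle_0 .
\]
At $\tau=1$, the terms other than the source are as follows.
\begin{itemize}
\item For $(G,K)=(g_8,K_-)$, the left-hand side is $0$, and the last term is $\frac{21}{32}\langle g_8\rangle_1$.
\item For $(G,K)=(\tilde g_9,K_+)$, the left-hand side is $2^{5/4}\Gamma(\frac14)\kappa_4$, and the last term is $-\frac{45}{32}\langle g_9\rangle_0$.
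\end{itemize}
In each source term, $\int fgK\,dr/r$ has degree $0$, so $\p_\tau$ can be moved onto $K$. At $\tau=1$,
\[
\int\cB(f,g)K_-\,dr=\frac34\int fg\,Y_-e^{-t}\frac{dt}t,\qquad
\int\cB(f,g)K_+\,dr=\frac34\int r\,fg\,Y_+e^{-t}\frac{dt}t,
\]
where $Y_\pm=L_2^{(\pm1/4)}/(8t)+L_3^{(\pm1/4)}$. Explicitly,
\[
Y_-=\frac{21}{256t}+\frac{49}{128}-\frac{75}{32}t+\frac{11}8t^2-\frac{t^3}6,\qquad
Y_+=\frac{45}{256t}+\frac{159}{128}-\frac{115}{32}t+\frac{13}8t^2-\frac{t^3}6 .
\]
Since $g_5=\frac r2(1-\frac45t)$ at $\tau=1$, formula \eqref{mellin} evaluates the terms containing $g_5$. Only the powers $t^2,t^3,t^4$ of $(1-\frac45t)Y_\pm$ contribute. With \eqref{match}, we find
\begin{align}
\tfrac{21}{32}(\kappa_3+\kappa_1\kappa_2)&=2^{-3/4}\,\tfrac{375}{4096}\sqrt\pi\,\Gamma(-\tfrac54),\nonumber\\
2^{5/4}\Gamma(\tfrac14)\,\kappa_4&=\tfrac{15}{16}(3\kappa_3+6\kappa_1\kappa_2+\kappa_1^3)-\tfrac{1743}{1024}\Gamma(\tfrac34)^2\kappa_1+\tfrac{2^{5/4}}{192}\,I,\label{k4}
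\end{align}
where $I=32\int t^{-3/4}Y_+E_6^2e^{-t}dt$. The first line gives $\kappa_3$.

\subsubsection*{The sign of $\kappa_4$}

Let $M(s)=\int t^{s-1}e^{-t}E_6^2\,dt$ and $\vartheta=t\p_t$. The function $f=t^{-1/8}e^{-t/2}E_6$ solves $\vartheta^2f=qf$, with $q=\frac1{64}-\frac{15}8t+\frac14t^2$. Hence $\vartheta^3(f^2)=4q\,\vartheta(f^2)+2(\vartheta q)f^2$. Taking Mellin transforms,
\[
(s+\tfrac54)M(s+2)=\tfrac{15}2(s+\tfrac34)M(s+1)+s(s+\tfrac14)(s+\tfrac12)M(s).
\]
Using this at $s=-\frac34,\frac14,\frac54$, we get $I=41M(\frac14)+\frac{39}4M(-\frac34)$. Now expand one factor $E_6$ as
\[
E_6=\frac{\Gamma(\frac34)}{\Gamma(-\frac32)}\sum_{n\ge0}\big(e_nt^n-e_{n+1/4}\,t^{n+1/4}\big),\qquad
e_\nu=\frac{\Gamma(\nu-\frac32)}{\Gamma(\nu+\frac34)\Gamma(\nu+1)},
\]
and integrate term by term with \eqref{mellin}. This gives $I=\sum_{n\ge0}\big(T(n)-T(n+\frac14)\big)$, where
\[
T(\nu)=\frac{\Gamma(\frac34)\Gamma(-\frac54)}{\Gamma(\frac14)\Gamma(-\frac32)}\cdot
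\frac{\Gamma(\nu-\frac32)}{\Gamma(\nu-1)}\,\frac{\Gamma(\nu+\frac14)}{\Gamma(\nu+\frac34)}\,\frac{\Gamma(\nu+\frac12)}{\Gamma(\nu+1)}
\Big(41+\frac{39(\nu-2)}{(4\nu-3)(\nu-\frac12)}\Big).
\]
The interchange is legitimate because $E_6>0$ for large $t$, $e_\nu>0$ for $\nu\ge2$, and $T(\nu)=O(\nu^{-3/2})$.

We have $T(0)=T(1)=0$ and, up to errors smaller than $10^{-3}$,
\[
\begin{array}{c|ccccccc}
\nu&1/4&5/4&2&9/4&3&13/4&4\\\hline
T(\nu)&104.106&-11.719&19.083&13.331&6.780&5.754&3.855
\end{array}
\]
On $[4,\infty)$, the prefactor of $T$ is positive and the four other factors are positive and decreasing. So the sum over $n\ge4$ lies between $0$ and $T(4)$, and $-85.7<I<-81.7$.

In \eqref{k4}, the first two terms on the right are $2.5865$ and $-1.6072$, to four decimals. Also $2^{5/4}/192\approx0.0123876$ and $2^{5/4}\Gamma(\frac14)\approx8.6232$. The right-hand side therefore lies in $(-0.083,-0.032)$, and $-0.01<\kappa_4<-0.003$.\qed

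\end{document}
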